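\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\td}{\mathrm{d}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Av}{\mathrm{Av}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\reg}{\mathrm{reg}}

\begin{document}

\begin{abstract}
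Let $G$ be a simply connected simple group. We show that the irreducible $G$-connections on a punctured projective line with principal unipotent monodromy at one puncture, and arbitrary prescribed formal types at the others, form a connected moduli space. The only possible exceptions are the types $B_{2k}$ and $C_\ell$, where there are at most two components. Outside these types, cohomological rigidity and physical rigidity are therefore equivalent for such connections. The proof combines the irregular Riemann--Hilbert correspondence with a point count in Yokonuma--Hecke algebras.
\end{abstract}

\title{On the Physical Rigidity of Connections with Principal Unipotent Monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section{Introduction}

\subsection{Two notions of rigidity}
Let $G$ be a simply connected simple group over $\bC$ of rank $\ell$, let $S\subset\bP^1$ be finite, and let $j:\bP^1-S\to\bP^1$ be the inclusion. A $G$-connection $\nabla$ on $\bP^1-S$ is \emph{irreducible} if it has no reduction to a proper parabolic subgroup. An irreducible $\nabla$ is \emph{cohomologically rigid} if
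\[
h^1(\nabla):=\dim H^1(\bP^1,j_{!*}\nabla^{\Ad})
\]
vanishes. We call it \emph{physically rigid} if every irreducible connection with the same formal types at the points of $S$ is isomorphic to $\nabla$. When one of the formal types is itself irreducible, the irreducibility of the competitors is automatic.

The first notion is a numerical condition on the formal types, while the second is a local-to-global principle. For $\GL_n$ they agree, by Katz \cite{Ka96} and Bloch--Esnault \cite{BE}. The proof produces an isomorphism from the Euler characteristic of $\mathrm{Hom}(\nabla,\nabla')$, and it has no counterpart for other groups. Yi \cite{Yi} proved physical rigidity for the connection of Frenkel and Gross \cite{FG}, as predicted in \cite{HNY}, and pointed out that the relation between the two notions is open for general $G$. The Frenkel--Gross connection has principal unipotent monodromy at $0$ and one very special irregular singularity. We will see that the condition at $0$ is what matters: the other singularities can be arbitrary, both in number and in type.

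\subsection{Main results}
Write $S=\{0,z_1,\dots,z_m\}$ with $m\geq1$. Fix a $G$-connection $\nabla_i$ on the punctured formal disk at each $z_i$. It may be irregular and ramified, and we make no genericity assumption. For a regular conjugacy class $C\subset G$, let $\cM(C)$ be the moduli space of irreducible $G$-connections on $\bP^1-S$ that are formally isomorphic to $\nabla_i$ at $z_i$ and regular singular at $0$ with monodromy in $C$. Through Stokes data, $\cM(C)$ is the space of $G$-orbits on a smooth variety; see \S\ref{s:monodromy}.

\begin{thm}\label{t:main}
Let $C$ be the principal unipotent class.
\begin{enumerate}
\item[(i)] If $G$ is simply laced, or of type $F_4$, $G_2$, or $B_\ell$ with $\ell$ odd, then $\cM(C)$ is connected or empty.
\item[(ii)] In the remaining types, $\cM(C)$ has at most two connected components.
\end{enumerate}
\end{thm}

The theorem holds whatever the dimension of $\cM(C)$. In dimension zero it extends the criterion of Katz:

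\begin{cor}\label{c:rigid}
Let $G$ be as in Theorem \ref{t:main}(i). Let $\nabla$ be an irreducible $G$-connection on $\bP^1-S$ that is regular singular at $0$ with principal unipotent monodromy. Then $\nabla$ is physically rigid if and only if it is cohomologically rigid. In that case, $\nabla$ is the only irreducible connection that has its formal types at $z_1,\dots,z_m$ and is regular singular at $0$ with unipotent monodromy. In the remaining types, cohomological rigidity implies that there are at most two such connections.
\end{cor}

\begin{proof}
By Lemma \ref{l:smooth} below, $\cM(C)$ is the set of orbits on a smooth variety of pure dimension $\dim G+h^1(\nabla)$, and all stabilizers are finite. If $h^1(\nabla)>0$, there are infinitely many orbits. If $h^1(\nabla)=0$, the orbits are the connected components, and Theorem \ref{t:main} applies. By the same lemma, an irreducible competitor with non-principal unipotent monodromy would then have $h^1<0$.
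\end{proof}

The method also gives information on the other regular classes.

\begin{thm}\label{t:regular}
Let $C$ be any regular conjugacy class.
\begin{enumerate}
\item[(i)] Suppose that $G$ is simply laced and that the moduli space for the principal unipotent class is nonempty. Then $\cM(C)$ has at most $2^\ell$ components. It has at most one in types $A_\ell$, $D_{2k+1}$ and $E_6$.
\item[(ii)] Suppose that one of the $\nabla_i$ is irreducible. Then $\cM(C)$ is nonempty and connected, in every type.
\end{enumerate}
\end{thm}

Part (ii) contains the physical rigidity of the Frenkel--Gross connection, for adjoint groups as well (\S\ref{ss:regular}). In \S\ref{ss:examples} we give two cohomologically rigid examples showing that the restrictions above are real. For $\Sp_4=\mathrm{Spin}_5$, two components occur in Theorem \ref{t:main}(ii). For $E_8$, there are formal types for which $\cM(C)$ is one point when $C$ is principal unipotent, and $256$ points when $C$ is general. Thus principal unipotent monodromy can be more rigid than generic monodromy.

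Beyond type $A$, physical rigidity has so far been established family by family. After \cite{Yi}, Hohl and Jakob \cite{HJ} treated Kloosterman and Airy connections using Stokes filtrations, and Chen and Yi \cite{CY} treated a class of $\theta$-connections. Kamgarpour and Whitbread \cite{KW} treated the elliptic isoclinic connections with unipotent monodromy for exceptional groups, by computer. In the tame case, Guralnick and Malle \cite{GM} proved uniqueness for triples in $G_2$ and $E_8$ containing the principal unipotent class. To our knowledge, Corollary \ref{c:rigid} is the first criterion outside type $A$ that leaves the formal types arbitrary at all points but one. It does not cover those of the above examples that have no point with regular monodromy.

As for connectedness, Shu \cite{Sh} proved that tame $\GL_n$-character varieties are irreducible for all eigenvalues. For general $G$, components of tame character varieties with a regular semisimple class were studied by point counting in \cite{KNP,KNWG}.

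\subsection{Outline of the proof of Theorem \ref{t:main}}
If we leave the monodromy at $0$ free, the Stokes data form a smooth irreducible variety $X$. The eigenvalues of this monodromy give a map $X\to T/W$. Let $X\to Y\to T/W$ be its Stein factorization. This follows Knop's treatment of moment maps \cite{Kn}. The argument has four steps.

\begin{itemize}
\item Step 1 (\S\ref{s:monodromy}): An irreducible connection with regular monodromy maps to a point where $Y\to T/W$ is \'etale.

\item Step 2 (\S\ref{s:special}): Distinct components of $\cM(C)$ map to distinct points of $Y$. For general $C$ this is the defining property of $Y$. For special $C$, we use that the logarithms of a given element of $T$ are Zariski dense in $\ft$. Hence every $C$ is a general member of the corresponding de Rham family. Playing the two algebraic structures against each other in this way is in the spirit of \cite{Si}.

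\item Step 3 (\S\ref{s:kummer}): After pullback to $T$ and normalization, $Y$ becomes an \'etale cover, and only \emph{isolated} characters occur in its monodromy. We prove this by counting points with Hecke algebras, a technique used in \cite{Lu,HMW,KW}. We never compute the count, but only show that it lies in a small subalgebra.

\item Step 4 (\S\ref{s:proof}): An \'etale point of $Y$ over the unipotent eigenvalue gives a $W$-fixed point of this cover. An elementary lemma on lattices shows that there is at most one such point, or two in types $B_{2k}$ and $C_\ell$.
\end{itemize}

\subsection{Further directions}
\subsubsection{Types $B$ and $C$}
In our example for $\Sp_4$, the two connections are separated by the sign of a Pfaffian. We do not determine for which formal types a second component occurs in higher rank.

\subsubsection{The $\ell$-adic case}
One can ask whether Corollary \ref{c:rigid} holds for wildly ramified local systems in positive characteristic. Our proof depends on Stokes data and does not address this.

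\subsection{Notations}
We fix a maximal torus and a Borel subgroup $T\subset B=TN$, with Lie algebras $\ft\subset\fg$ of $T$ and $G$, roots $\Phi$ and Weyl group $W$. For $w\in W$, let $\dot w$ be its Tits representative. The coroot lattice is $\Lambda=X_*(T)=\pi_1(T)$, and $T_{\mathrm{ad}}=T/Z(G)$. The adjoint quotient $\chi:G\to T/W$ is smooth at regular elements, and each of its fibers contains exactly one regular class \cite{St65}.

For a character $\theta:\Lambda\to\bC^\times$, put $\Phi_\theta=\{\alpha\in\Phi:\theta(\alpha^\vee)=1\}$. We call $\theta$ \emph{isolated} if $\Phi_\theta$ has rank $\ell$. There are finitely many isolated characters, all of finite order.

\section{The monodromy map}\label{s:monodromy}

\subsection{Recollection on Stokes data}
\subsubsection{}\label{sss:local}
Let $\nabla_*$ be a $G$-connection on a punctured formal disk with coordinate $s$. By the Levelt--Turrittin theorem \cite{BV83}, it has an irregular part $Q\in s^{-1/b}\ft[s^{-1/b}]$. The centralizer $H$ of $Q$ is a Levi subgroup containing $T$. Continuation around the origin replaces $Q$ by $\varphi Q$ for some $\varphi\in W$. Given $Q$, the connection is classified by the $H$-conjugacy class $\cC$ of its formal monodromy $h_*\in H\dot\varphi$, and $\Aut(\nabla_*)=Z_H(h_*)$.

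A general direction determines a parabolic subgroup with Levi factor $H$: the roots of its unipotent radical are those $\alpha$ for which $e^{\alpha(Q)}$ decays. As the direction makes one turn, we obtain a sequence
\[
P_j=HU_j\quad(0\le j\le r),\qquad P_r=\dot\varphi P_0\dot\varphi^{-1}.
\]
We may assume that $B\subset P_0$ and that $\dot\varphi$ normalizes $N_H=N\cap H$. In the regular singular case, $H=G$, $r=0$ and $\varphi=1$. Put
\[
\Xi_*=G\times U_0\times\dots\times U_r\times\cC .
\]
To a point $(x,u_0,\dots,u_r,h)$ we attach $x_j=xu_0\cdots u_{j-1}$ and
\begin{equation}\label{eq:g}
g=x\,u_0\cdots u_r\,h\,x^{-1}.
\end{equation}
The variety $X_*\subset G\times\prod_jG/P_j$ of Stokes data consists of the resulting tuples $(g,x_0P_0,\dots,x_rP_r)$. Such a tuple is a monodromy together with a chain of flags in prescribed relative positions, with formal monodromy in $\cC$.

To lift a point of $X_*$ to $\Xi_*$, one chooses $x$ in a $P_0$-torsor, and then $u_{j-1}$ in a torsor under $U_{j-1}\cap U_j$ for $j=1,\dots,r$. This determines $u_r$ and $h$. So $\Xi_*\to X_*$ is smooth with irreducible fibers, and $X_*$ is smooth and irreducible. Counting the sign changes of the functions $\mathrm{Re}\,\alpha(Q)$ shows that $\sum_j\dim U_j/(U_{j-1}\cap U_j)$ is the irregularity of $\nabla_*^{\Ad}$. Hence
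\begin{equation}\label{eq:dim}
\dim X_*=\dim G-\dim\Aut(\nabla_*)+\mathrm{Irr}(\nabla_*^{\Ad}).
\end{equation}

The choices of a coset $xU_0$ for which $h=h_*$ form an $\Aut(\nabla_*)$-torsor $X_*'\to X_*$. It is irreducible, being an image of $G\times\prod U_j$.

A point of $X_*$ defines Stokes filtrations on each representation $V$. For a weight $\omega$ and a direction in the $j$-th sector, $V_{\le\omega(Q)}$ is the translate by $x_j$ of the sum of the weight spaces $V_{\omega'}$ for which $e^{\omega'(Q)-\omega(Q)}$ is bounded.

\subsubsection{}
Apply this to $\nabla_1,\dots,\nabla_m$, and put
\[
\Xi=\prod\Xi_i,\qquad X=\prod X_i,\qquad X'=\prod X_i'.
\]
On each of these varieties we write $\mu=g_1\cdots g_m$. Fix a base point in $\bP^1-S$ and standard paths to the punctures. A \emph{framing} of a connection is a trivialization of its fiber at the base point. A \emph{marking} is a choice of formal isomorphisms with the $\nabla_i$. We use the irregular Riemann--Hilbert correspondence in the following form.

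\begin{enumerate}
\item[(RH1)] Consider framed connections with formal types $\nabla_i$ at $z_i$ and a regular singularity at $0$. Their isomorphism classes correspond bijectively and $G$-equivariantly to the points of $X$. Framed and marked connections correspond to the points of $X'$. Morphisms of vector bundles with connection are the linear maps that respect the monodromies and the Stokes filtrations.
\item[(RH2)] In an algebraic family of framed and marked connections over a smooth base, the point of $X'$ depends holomorphically on the parameter.
\end{enumerate}

For $\GL_n$, (RH1) is the theorem of Deligne and Malgrange \cite[Ch.~IV]{Ma}. For reductive groups see \cite[Theorem 3.5.3]{HJ}, and also \cite[\S4]{BBMY} and \cite{BY}. Statement (RH2) is the asymptotic existence theorem with parameters \cite[Part I]{BV89}, applied in a faithful representation.

We write $\nabla_x$ for the connection attached to $x$. Its monodromy at $0$ is $\mu(x)$. We orient the loop so that $\td-\lambda\,\td z/z$ has monodromy $\exp(2\pi i\lambda)$.

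\subsection{Smoothness}
Let $X^\circ\subset X$ be the locus where $\nabla_x$ is irreducible and $\mu(x)$ is regular. Put $X_C=X^\circ\cap\mu^{-1}(C)$, so that $\cM(C)=X_C/G$ and $\pi_0(\cM(C))=\pi_0(X_C)$.

\begin{lem}\label{l:smooth}
The locus of $x\in X$ with $\nabla_x$ irreducible is Zariski open. At such a point the stabilizer is finite, $\mu$ is smooth, and
\[
h^1(\nabla_x)=\dim X-\dim G-\dim Z_G(\mu(x)).
\]
In particular $\chi\mu$ is smooth on $X^\circ$, and its fiber $X_C$ has pure dimension $\dim G+h^1$.
\end{lem}

\begin{proof}
The connection is reducible exactly when, for some fundamental representation $V$, a line $L$ in the closed $G$-orbit of $\bP(V)$ is the fiber of a subconnection. By (RH1), this means that $L$ is stable under the $g_i$ and that, at each $z_i$, there is a single-valued exponent $\omega(Q)$ with $L\subset V_{\le\omega(Q)}$ in every general direction. This is a closed condition on $(x,L)$, and $L$ varies in a projective variety. So the reducible locus is closed.

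Let $\nabla_x$ be irreducible. The centralizer of a nonzero element of $\fg$ lies in a proper parabolic subgroup, so $\nabla_x^{\Ad}$ has no horizontal sections. Thus the stabilizer $\Aut(\nabla_x)$ is finite.

Trivialize the tangent bundle of $G$ on the right, and let $\xi\in\fg$ be orthogonal to the image of $\td\mu$ for the Killing form. Conjugating the factors of $X$ one after another shows that $\xi$ is fixed by $g_1,\dots,g_m$. Varying $u_j$ in \eqref{eq:g} then shows that $\xi$ is orthogonal to $\Ad(x_j)\mathrm{Lie}\,U_j$, so that $\xi\in\Ad(x_j)\mathrm{Lie}\,P_j$. Hence $\xi$ lies in the Lie algebra of the stabilizer, and $\xi=0$.

By the Euler--Poincar\'e formula \cite[\S2.9]{Ka90}, $h^1(\nabla_x)+2\dim G$ is the sum over $S$ of the right-hand sides of \eqref{eq:dim}. This gives the formula for $h^1$.
\end{proof}

\subsection{The Stein factorization}
From now on we assume that some $\nabla_x$ is irreducible; otherwise every $\cM(C)$ is empty. Then $\chi\mu$ is dominant. Let $Y$ and $Y'$ be the normalizations of $T/W$ in the algebraic closures of $\bC(T/W)$ inside $\bC(X)$ and $\bC(X')$. They are irreducible and finite over $T/W$. Since $X$ and $X'$ are normal, we get morphisms $X\to Y$ and $X'\to Y'$. Their general fibers are irreducible.

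\begin{lem}\label{l:etale}
The map $Y\to T/W$ is \'etale at the image of every point of $X^\circ$. The same holds for $Y'$ and the preimage $X'^\circ$ of $X^\circ$.
\end{lem}

\begin{proof}
By Lemma \ref{l:smooth}, $\chi\mu$ has a local holomorphic section through the given point. It induces a local section of $Y\to T/W$. As $Y$ is normal, it is analytically irreducible at each point, so this section is a local isomorphism. The proof for $Y'$ is the same.
\end{proof}

\section{A specialization property}\label{s:special}
Each component of $X_C$ maps to a single point of $Y$, which lies over $\chi(C)$.

\begin{prop}\label{p:special}
For every regular class $C$, the map $\pi_0(X_C)\to Y$ is injective.
\end{prop}

\subsection{The de Rham family}
Write $\nabla_i=\td+a_i$. For regular $\lambda\in\ft$, let $\cZ_\lambda$ be the set of isomorphism classes of the following data:
\begin{itemize}
\item a $G$-bundle $\cE$ on $\bP^1$ with a framing;
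\item a connection on $\cE|_{\bP^1-S}$ with a simple pole at $0$, whose residue is conjugate to $-\lambda$;
\item trivializations $\iota_i$ of $\cE$ on the formal disks at the $z_i$, in which the connection is $\td+a_i$.
\end{itemize}
Restriction to $\bP^1-S$ gives a map $\rho:\cZ_\lambda\to X'$, with image over $\chi(\exp2\pi i\lambda)$. Let $X'_\lambda$ be the fiber of $X'^\circ$ over this point.

\begin{lem}\label{l:lattice}
Every point of $X'_\lambda$ has exactly one preimage in $\cZ_\lambda$. Its bundle $\cE$ belongs to a finite set $\Sigma$ of isomorphism classes that does not depend on the point or on $\lambda$.
\end{lem}

\begin{proof}
The marking determines the extension of the bundle over the $z_i$, so we only need to consider the point $0$. Let $t=\exp(2\pi i\lambda)$. The group $Z_G(t)$ is connected, and its roots take nonzero integer values on $\lambda$. Those with positive values define a Borel subgroup $B_\lambda\subset Z_G(t)$. A logarithmic connection with residue $-\lambda$ is holomorphically equivalent to one in Levelt's normal form
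\[
\td-\Big(\lambda+\sum_{\alpha(\lambda)\in\bZ_{>0}}z^{\alpha(\lambda)}\nu_\alpha\Big)\frac{\td z}{z},\qquad \nu_\alpha\in\fg_\alpha;
\]
see \cite{BV83}. With $\nu=\sum\nu_\alpha$, this has fundamental solution $z^\lambda z^\nu$ and monodromy $t\exp(2\pi i\nu)$. Every class with semisimple part $t$ arises in this way, which proves existence.

A meromorphic isomorphism between two normal forms is $z^\lambda bz^{-\lambda}$, where $b\in Z_G(t)$ and $\Ad(b)\nu=\nu'$. If the monodromy is regular, then $\nu$ and $\nu'$ are regular nilpotent for $Z_G(t)$. This forces $b\in B_\lambda$, so the isomorphism is holomorphic at $0$. Uniqueness follows.

The polar divisor of the connection is bounded by a divisor $D$ that depends only on the $a_i$. The bundle $\cE$ is induced from $\cO(1)$ by a dominant coweight $\eta$. Let $\alpha$ be a simple root, and let $P\supset B$ be the corresponding maximal parabolic. By irreducibility, the second fundamental form of the natural $P$-reduction of $\cE$ is nonzero. It is a section of
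\[
\bigoplus_\beta\cO(-\langle\beta,\eta\rangle)\otimes\Omega^1(D),
\]
where $\beta$ runs over the roots of the unipotent radical of $P$. Since $\langle\beta,\eta\rangle\ge\langle\alpha,\eta\rangle$, we get $0\le\langle\alpha,\eta\rangle\le\deg D-2$. This leaves finitely many $\eta$.
\end{proof}

\begin{lem}\label{l:finite type}
The data above with $\cE\in\Sigma$ and variable $\lambda$ are parametrized by an algebraic space $\cZ$ of finite type over $\ft^{\reg}$.
\end{lem}

\begin{proof}
The only issue is that $\iota_i$ has infinitely many coefficients. We use finite determinacy. By the Levelt--Turrittin theorem, there is $c\geq0$ such that, for all large $n$, the operator $\td+\mathrm{ad}\,a_i$ is injective on $s^n\fg[\![s]\!]$ and the image of this space contains $s^{n+c}\fg[\![s]\!]\td s$. Fix $n$ large compared with $c$ and with the pole order of $a_i$.

Over any $\bC$-algebra, a connection congruent to $\td+a_i$ modulo $s^{n+c}$ is carried to $\td+a_i$ by a unique gauge transformation congruent to $1$ modulo $s^n$. Indeed, solving the linearized equation raises the order of the error, and iterating gives existence. Uniqueness holds because the logarithm of an automorphism is horizontal.

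Now fix $\cE$ and $n'\gg n$. Consider the scheme of finite type that parametrizes $\lambda$, the framing, the connection, and $n'$-jets of trivializations in which these congruences hold. Truncating the $\iota_i$ and then correcting them as above exhibits the functor of our data on $\cE$ as a retract of this scheme, hence as a closed subscheme. The group $\Aut(\cE)$ acts freely on it, because of the framing. We let $\cZ$ be the disjoint union of the quotients over $\cE\in\Sigma$.
\end{proof}

\subsection{Proof of Proposition \ref{p:special}}
Partition $\cZ$ into finitely many smooth varieties. There is a dense Zariski open subset $\ft^\circ\subset\ft^{\reg}$ over which each of them is smooth and is a topologically locally trivial fibration. Let $t\in T$ lie over $\chi(C)$. The solutions of $\exp(2\pi i\lambda)=t$ form a coset of $\Lambda$, which is Zariski dense in $\ft$. \emph{We may therefore choose such a $\lambda$ in $\ft^\circ$.}

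Let $\Delta\subset\ft^\circ$ be a small ball around $\lambda$. Over $\Delta$, our partition breaks into finitely many manifolds $\cZ^a$. Each is a submersion onto $\Delta$, with connected fibers $\cZ^a_{\lambda'}$ of some dimension $d_a$. By (RH2), $\rho$ is holomorphic on $\cZ^a$. Hence
\[
O^a_{\lambda'}=\cZ^a_{\lambda'}\cap\rho^{-1}(X'^\circ)
\]
is the complement of a closed analytic subset of $\cZ^a_{\lambda'}$, and is connected or empty. By Lemma \ref{l:lattice}, $\rho$ maps $\bigsqcup_aO^a_{\lambda'}$ bijectively onto $X'_{\lambda'}$, which is a manifold of dimension $d=\dim X'-\ell$.

The nonempty pieces thus have $d_a\le d$. Those with $d_a=d$ map onto disjoint connected open sets. The complement of these open sets is closed and is covered by the images of finitely many complex manifolds of smaller dimension. It has empty interior and does not disconnect any component, since a general path avoids it. We conclude that, for every $\lambda'\in\Delta$,
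\begin{equation}\label{eq:pi0}
\pi_0(X'_{\lambda'})=\{a:\ d_a=d,\ O^a_{\lambda'}\neq\emptyset\}.
\end{equation}

Suppose that two components $a\ne a'$ of $X'_\lambda$ have the same image $y'\in Y'$. Choose local sections of $\cZ^a$ and $\cZ^{a'}$ through points of $O^a_\lambda$ and $O^{a'}_\lambda$. For $\lambda'$ near $\lambda$, they give two points of $X'_{\lambda'}$, which lie in different components by \eqref{eq:pi0}. Their images in $Y'$ are close to $y'$ and lie over the same point of $T/W$, so they coincide by Lemma \ref{l:etale}. For general $\lambda'$ this contradicts the irreducibility of the general fiber of $X'\to Y'$. Hence $\pi_0(X'_\lambda)\to Y'$ is injective.

Finally, $X'\to X$ is a torsor under $K=\prod\Aut(\nabla_i)$. This group acts on $Y'$ through a finite quotient, and $\bC(Y')^K=\bC(Y)$. So $Y=Y'/K$, and $\pi_0(X_C)=\pi_0(X'_\lambda)/K$ injects into $Y$. \qed

\section{A Kummer property}\label{s:kummer}
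Let $\tY$ be the normalization of $Y\times_{T/W}T$. It is finite over $T$, and $W$ permutes its components transitively.

\begin{prop}\label{p:kummer}
The map $\tY\to T$ is \'etale. Every character of $\pi_1(T)=\Lambda$ that occurs in the permutation representation on a fiber is isolated.
\end{prop}

\subsection{Reduction to finite fields}\label{ss:spread}
Choose a dense open subset $T^\circ\subset T^{\reg}$ over which $\tY$ is \'etale. Consider $\mu:\Xi\to G$. For regular $t$ we have $(\chi\mu)^{-1}(\chi(t))=G\times^T\mu^{-1}(t)$. So, after shrinking $T^\circ$, the map $\mu^{-1}(T^\circ)\to\tY|_{T^\circ}$ is surjective, with geometrically irreducible fibers of constant dimension $d$.

Let $M$ be a positive integer that kills all isolated characters. Choose a connected \'etale Galois cover of $T^\circ$, with group $\Pi$, that splits both $\tY$ and the $M$-th power map of $T$. The isolated characters can then be viewed as characters of $\Pi$, through its quotient $\Lambda/M\Lambda$.

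We spread out all these data over a finitely generated ring and specialize at a general closed point. This gives the same situation over a finite field $k_0$, with all groups split, the $\Pi$-cover geometrically connected, and each $\cC$ a single geometric orbit. We will enlarge $k_0$ in the proof of Lemma \ref{l:class}. Let $k\supset k_0$ be a field with $q$ elements, and put
\[
F(g)=\#\,\mu^{-1}(g)(k)\quad(g\in G(k)),\qquad F_N(t)=\sum_{u\in N(k)}F(tu)\quad(t\in T(k)).
\]
We identify functions on finite groups with elements of their group algebras. For an algebraic subgroup $R\subset G$, let $e_R$ be the idempotent that averages over $R(k)$.

\subsection{An algebra of functions on the torus}
Fix a generator of $k^\times$, and use it to view characters $\theta$ of $T(k)=\Lambda\otimes k^\times$ as characters of $\Lambda$. Let $W_\theta$ be the Weyl group of $\Phi_\theta$, and let $T_\theta\subset T$ be the subtorus generated by the coroots of $\Phi_\theta$. Put $\Gamma=T(k_0)$. We write
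\[
\theta\sim\theta'\quad\text{if}\quad\Phi_\theta=\Phi_{\theta'}\ \text{ and }\ \theta=\theta'\text{ on }\Gamma\, T_\theta(k).
\]
Let $\cF\subset\bC[T(k)]$ consist of the functions $f$ whose Fourier transform $\hat f(\theta)=\sum_tf(t)\theta(t)$ is constant on equivalence classes. It is a subalgebra for convolution, stable under $W$ and under $t\mapsto t^{-1}$. It contains $\Gamma$ and the elements $\sigma_\alpha=\sum_{a\in k^\times}\alpha^\vee(a)$.

\begin{lem}\label{l:F}
There is a proper closed subset $T^{\mathrm{bad}}\subset T$, independent of $k$, outside which every $f\in\cF$ agrees with a linear combination of isolated characters.
\end{lem}

\begin{proof}
The characters that agree with $\theta$ on $\Gamma T_\theta(k)$ make up the class of $\theta$, together with some classes having strictly larger root systems. By triangularity, $\cF$ is spanned by the functions $\theta^{-1}\cdot\mathbf 1_{\Gamma T_\theta(k)}$. If $\theta$ is isolated, this function is $\theta^{-1}$. So we can take for $T^{\mathrm{bad}}$ the union of the sets $\Gamma T'$, where $T'$ runs over the proper subtori generated by coroots.
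\end{proof}

\subsection{A subalgebra of the Yokonuma--Hecke algebra}
Let $H\supset T$ be a Levi subgroup, possibly $G$ itself, with Weyl group $W_H$ and length function $l$. The algebra $\cH_H=e_{N_H}\bC[H(k)]e_{N_H}$ has the basis $t\tau_w$, where $t\in T(k)$, $w\in W_H$ and $\tau_w=e_{N_H}\dot we_{N_H}$. Yokonuma's relations \cite{Yo} are
\begin{equation}\label{eq:relations}
\tau_wt=w(t)\tau_w,\qquad \tau_w\tau_{w'}=\tau_{ww'}\ \text{ if the lengths add},\qquad
q\,\tau_s^2=\alpha^\vee(-1)\tau_1+\sigma_\alpha\tau_s
\end{equation}
for a simple reflection $s=s_\alpha$ of $W_H$. Here representatives in $H(k_0)$ other than those of a pinning of $H$ change the relations only by factors in $\Gamma$, which will never matter. It follows that
\[
\cH_H^\flat=\bigoplus_{w\in W_H}\cF\tau_w
\]
is a subalgebra. It is a variant of the algebra of braids and ties \cite{AJ}.

For $a\in\bC[H(k)]$, let $\Av_H(a)$ be the mean of its $H(k)$-conjugates. It acts on an irreducible representation $\pi$ by the scalar $\tr(a|\pi)/\dim\pi$.

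\begin{lem}\label{l:Av}
If $y\in\cH_H^\flat$ commutes with $T(k)$, then $\Av_H(y)e_{N_H}\in\cH_H^\flat$.
\end{lem}

\begin{proof}
Write $e=e_{N_H}$. The element in question is the mean of $(exe)\,y\,(ex^{-1}e)$ over $x\in H(k)$. By the Bruhat decomposition, it is a scalar multiple of $\sum_wq^{l(w)}\tau_w\,y\,(e\dot w^{-1}e)$.
\end{proof}

\subsection{Twisted conjugacy classes}
Now let $(H,\varphi,\cC)$ be one of our local data, and put $\delta_\cC=\sum_{h\in\cC(k)}h$. This element commutes with $H(k)$.

\begin{lem}\label{l:class}
If $k_0$ is large enough, then $\delta_\cC e_{N_H}\in\dot\varphi\,\cH_H^\flat$ for every $k$.
\end{lem}

\begin{proof}
For $v=w\varphi\in W_H\varphi$, put $l(v)=l(w)$ and $\tau_v=e_{N_H}\dot ve_{N_H}$. For $b\in\cH_H\dot\varphi$, put
\[
I(b)=\sum_{h\in\cC(k)}b(h),\qquad L_b(t)=I(tb).
\]
The coefficient of $t\tau_v$ in $\delta_\cC e_{N_H}$ is the number of $k$-points of $\cC\cap N_Ht\dot vN_H$. Up to a factor depending only on $v$, this is $L_{\tau_v}(t)$. So we must show that every $\tau_v$ lies in
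\[
\cB=\{b:\ L_b\in\cF\}.
\]
This is a left $\cF$-module. Since $I$ is invariant under $H(k)$-conjugation, we have $L_{\tau_sb}(t)=L_{b\tau_s}(s(t))$. Hence $\tau_sb\in\cB$ if and only if $b\tau_s\in\cB$.

We argue by induction on $l(v)$. Suppose that $l(svs)=l(v)$ and $svs\ne v$. Then $\{v,svs\}=\{sv',v's\}$ for some shorter $v'$, so $\tau_v\in\cB$ if and only if $\tau_{svs}\in\cB$. Suppose that $l(svs)<l(v)$. Then $\tau_v\in\cB$ if and only if $\tau_{svs}\tau_s^2\in\cB$, and this holds by \eqref{eq:relations} and induction.

We now use the theorem on minimal length elements \cite{GP,GKP}; see \cite[Theorem 3.2 and \S7]{He} and \cite{HN}. It states that conjugations by simple reflections, none of which increases the length, bring any $v$ to an element of $W_J\varphi$ with no nonzero fixed vector in the span of $J$, for some $\varphi$-stable set $J$ of simple roots of $H$. So we may assume that $v$ has this form. Let $T_v\subset T$ be the image of $t\mapsto t\,v(t)^{-1}$. This subtorus contains the images of the coroots of $J$.

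We first bound the support of $L_{\tau_v}$. Let $R\subset H$ be the standard parabolic of type $J$. It is normalized by $\dot v$. The quotient of $\langle R,\dot v\rangle$ by $[R,R]T_v$ is abelian and contains $T/T_v$. If $h\in\cC\cap N_Ht\dot vN_H$, then $t=h\dot v^{-1}$ in this quotient. All elements of $\cC(\bar k_0)$ are conjugate, so they have the same finite order, and $\dot v$ has finite order too. Hence $t$ lies in one of finitely many cosets of $T_v$, which do not depend on $k$. We enlarge $k_0$ so that each of these cosets meets $\Gamma$. Then $L_{\tau_v}$ is supported on $\Gamma T_v(k)$.

Next, $\cC(k)$ is stable under conjugation by $T_{\mathrm{ad}}(k)$, because $\cC$ is a geometric orbit. Therefore $L_{\tau_v}$ is invariant under translation by the elements $a\,v(a)^{-1}\in T(k)$, for $a\in T_{\mathrm{ad}}(k)$. Suppose that $\hat L_{\tau_v}(\theta)\neq0$, and extend $\theta$ to a character $\tilde\theta$ of $X_*(T_{\mathrm{ad}})\supset\Lambda$. The invariance says that $v$ fixes $\tilde\theta$. Now $\tilde\theta$ is a point of a maximal torus of the simply connected group with root system $\Phi^\vee$. By Steinberg's theorem \cite{St68}, its stabilizer in $W$ is $W_\theta$. Thus $v\in W_\theta$, and so $T_v\subset T_\theta$.

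In summary, $\hat L_{\tau_v}(\theta)$ vanishes unless $v\in W_\theta$, and in that case it depends only on the restriction of $\theta$ to $\Gamma T_\theta(k)$. Hence $L_{\tau_v}\in\cF$.
\end{proof}

\subsection{Irregular singularities}
For the $i$-th local datum, put
\[
E_i=e_{U_0}\cdots e_{U_r}\delta_\cC\in\bC[G(k)].
\]
By \eqref{eq:g}, $F$ is a scalar multiple of $\Av_G(E_1)\cdots\Av_G(E_m)$.

\begin{lem}\label{l:FN}
We have $\Av_G(E_i)e_N\in\cH_G^\flat$ for each $i$. Consequently $F_N\in\cF$.
\end{lem}

\begin{proof}
Write $E=E_i$. The element $\kappa=\Av_H(e_{N_H})e_{N_H}$ is central in $\cH_H$. For an irreducible representation $\sigma$ of $H(k)$, it acts on $\sigma^{N_H}$ by $\dim\sigma^{N_H}/\dim\sigma$. So $\kappa$ is invertible in $\cH_H$. It lies in $\cH_H^\flat$ by Lemma \ref{l:Av}, and so does its inverse, which is a polynomial in $\kappa$. Put $y=\kappa^{-1}E$. Since $E$ commutes with $H(k)$, the element $y$ commutes with $T(k)$.

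Let $\pi$ be an irreducible representation of $G(k)$ with $\pi^N\ne0$. Both $E$ and $y$ map $\pi$ into $\pi^{U_0}$. Decompose $\pi^{U_0}=\bigoplus_\sigma\sigma\otimes M_\sigma$ under $H(k)$. By the Mackey formula for Harish-Chandra induction, every $\sigma$ that occurs has $\sigma^{N_H}\neq0$. As $E$ acts through the spaces $M_\sigma$, we get
\[
\tr(y|\pi)=\sum_\sigma\dim\sigma\cdot\tr(E|M_\sigma)=\tr(E|\pi).
\]
This holds for all such $\pi$, so $\Av_G(E)e_N=\Av_G(y)e_N$. By Lemma \ref{l:Av}, it remains to check that $y\in\cH_G^\flat$.

By Lemma \ref{l:class}, $\delta_\cC e_{N_H}=\dot\varphi c$ with $c\in\cH_H^\flat$. Each $N_HU_j$ equals $\dot w_jN\dot w_j^{-1}$ for some $w_j\in W$, with $w_0=1$ and $w_r=\varphi$. Therefore
\[
y=\kappa^{-1}e_{N_HU_0}\cdots e_{N_HU_r}\,\dot\varphi\,c
=(\kappa^{-1}e_N)\,(e_N\dot w_0^{-1}\dot w_1e_N)\cdots(e_N\dot w_{r-1}^{-1}\dot w_re_N)\,(c\,e_N).
\]
Multiplication by $e_{U_0}$ maps $\cH_H^\flat$ into $\cH_G^\flat$, so every factor lies in $\cH_G^\flat$. This proves the first claim. It follows that $Fe_N\in\cH_G^\flat$, and $F_N$ is the coefficient of $\tau_1$ in $Fe_N$.
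\end{proof}

\subsection{Proof of Proposition \ref{p:kummer}}
Let $\psi$ be the permutation character of $\Pi$ on a fiber of $\tY$ over $T^\circ$. For $t\in T^\circ(k)$, the Lang--Weil estimate gives
\begin{equation}\label{eq:LW}
q^{-d}F(t)=\psi(\mathrm{Frob}_t)+O(q^{-1/2}),
\end{equation}
uniformly in $t$ and $k$. As $t$ is regular, $F_N(t)=|N(k)|F(t)$. By Lemmas \ref{l:F} and \ref{l:FN}, the left side of \eqref{eq:LW} agrees outside $T^{\mathrm{bad}}$ with a linear combination of isolated characters of $T(k)$. By Kummer theory, these are the isolated characters of $\Pi$ evaluated at $\mathrm{Frob}_t$.

By the Chebotarev theorem, for large $q$ every conjugacy class of $\Pi$ is the Frobenius class of some $t\in T^\circ(k)-T^{\mathrm{bad}}$. So the distance from $\psi$ to the span of the isolated characters is $O(q^{-1/2})$. This distance does not depend on $q$, and hence is zero. Thus $\psi$ is a sum of isolated characters.

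In particular, the monodromy of the complex cover $\tY|_{T^\circ}$ factors through $\Lambda/M\Lambda$. So this cover extends to a finite \'etale cover of $T$, which equals $\tY$ by normality. \qed

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

\subsection{Fixed points of the Weyl group}\label{ss:fixed}
Let $C$ be the principal unipotent class, and assume that $\cM(C)\neq\emptyset$. By Lemma \ref{l:etale} and Proposition \ref{p:special}, $\pi_0(\cM(C))$ injects into the set of points $y\in Y$ over $\chi(1)$ at which $Y\to T/W$ is \'etale. For such a point, $(y,1)$ is a smooth point of $Y\times_{T/W}T$. It is therefore a point of $\tY$, and it is fixed by $W$.

Choose one of these fixed points. Its component is $W$-stable, so $\tY$ is connected. By Proposition \ref{p:kummer}, our choice identifies the fiber of $\tY$ over $1$ with $\Lambda/\Lambda'$, for a $W$-stable sublattice $\Lambda'$ of finite index. This identification is $W$-equivariant, and all characters of $\Lambda/\Lambda'$ are isolated. We obtain
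\begin{equation}\label{eq:bound}
\#\pi_0(\cM(C))\le\#(\Lambda/\Lambda')^W,\qquad \deg(Y\to T/W)=\#(\Lambda/\Lambda').
\end{equation}
Theorem \ref{t:main} now follows from the first part of the next lemma.

\subsection{A lemma on lattices}
\begin{lem}\label{l:lattices}
Let $\Lambda'\subset\Lambda$ be a $W$-stable sublattice of finite index such that all characters of $\Lambda/\Lambda'$ are isolated.
\begin{enumerate}
\item[(i)] The group $(\Lambda/\Lambda')^W$ is trivial in the types listed in Theorem \ref{t:main}(i), and has order at most $2$ in the other types.
\item[(ii)] If $G$ is simply laced, then $2\Lambda\subset\Lambda'$. In types $A_\ell$, $D_{2k+1}$ and $E_6$, we have $\Lambda'=\Lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $c$ be a Coxeter element. The kernel and the cokernel of $1-c$ on $\Lambda/\Lambda'$ have the same order, which is at most $\det(1-c)=\#Z(G)$. This proves (i) in types $F_4$, $G_2$, $C_\ell$ and $B_{2k}$.

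In type $B_\ell$, the lattice $\Lambda\subset\bZ^\ell$ consists of the vectors with even sum, and the coroots are $\pm e_i\pm e_j$ and $\pm2e_i$. Extend an isolated character $\theta$ to $\bZ^\ell$. If $\theta(e_i)^2\ne1$, the indices $j$ with $\theta(e_j)=\theta(e_i)^{\pm1}$ contribute a factor of type $A$ to $\Phi_\theta$, of rank one less than their number. This is impossible, so $\theta(2e_i)=1$ for all $i$. Hence $\Lambda/\Lambda'$ is a quotient of the space of vectors of even weight in $\mathbb F_2^\ell$. For odd $\ell\geq3$, this space is a nontrivial irreducible module for the symmetric group, and (i) follows.

Let $G$ be simply laced, and let $A$ be the character group of $\Lambda/\Lambda'$. Suppose that $A\ne1$. All coroots have the same order $n>1$ in $\Lambda/\Lambda'$. For a root $\alpha$, choose $\theta\in A$ such that $\zeta=\theta(\alpha^\vee)$ has order $n$. Then $A$ contains
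\[
\theta/s_\alpha\theta:\ \nu\mapsto\zeta^{\langle\alpha,\nu\rangle}.
\]
This character is isolated, so $n$ divides some nonzero Cartan integer $\langle\alpha,\beta^\vee\rangle$. Hence $n=2$. Thus $A\subset X^*(T)/2X^*(T)$, and $A$ contains the image of the root lattice.

Every nonzero class in $X^*(T)/\bZ\Phi$ contains a minuscule weight $\omega$. The character $(-1)^\omega$ is not isolated, since its roots are those orthogonal to $\omega$. So $A$ contains no such character, and $A$ equals the image of the root lattice. In particular, $A$ is generated by elements of the form $\theta/s_\alpha\theta$. Dually, $(\Lambda/\Lambda')^W=0$.

Finally, in types $D_{2k+1}$ and $E_6$ there is a minuscule weight in $\bZ\Phi+2X^*(T)$, so $A\neq1$ is impossible. In type $A_\ell$, only the trivial character is isolated.
\end{proof}

\subsection{Other regular classes}\label{ss:regular}
\begin{proof}[Proof of Theorem \ref{t:regular}]
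By Proposition \ref{p:special}, $\cM(C)$ has at most $\deg(Y\to T/W)$ components. So (i) follows from \eqref{eq:bound} and Lemma \ref{l:lattices}(ii).

For (ii), suppose that $\nabla_1$ is irreducible. Then every $\nabla_x$ is irreducible, and $\mu$ is smooth on $X$. Moreover $Z_H(h_*)=\Aut(\nabla_1)$ is finite. A connected group that has an automorphism with finitely many fixed points is solvable \cite[\S10]{St68}. Hence $H=T$ and $\cC=T\dot\varphi$.

The element $y$ in the proof of Lemma \ref{l:FN} then satisfies $y=e_By$. So $F$ acts by zero on $\mathrm{Ind}_B^G\theta$ for every $\theta\neq1$, because this representation has no $B(k)$-fixed vectors. The trace of $F$ on it is a nonzero multiple of $\hat F_N(\theta)$. Therefore $F_N$ is constant. By \eqref{eq:LW}, $\psi$ is constant, so $\tY\to T$ is a trivial cover; and $F_N\ne0$ for large $q$.

Given $t\in T(\bC)$, we can include $t$ among the data spread out in \S\ref{ss:spread}. Since $F_N$ vanishes nowhere, $\mu(X)$ meets $tN$. As $\mu(X)$ is open and regular elements are dense in $tN$, it contains the regular class over $\chi(t)$. So every $\cM(C)$ is nonempty. Now $\tY$ is connected by \S\ref{ss:fixed}, and hence $Y=T/W$.
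\end{proof}

Physical rigidity in the situation of (ii) passes to a quotient $G/Z$ by a central subgroup. A $G/Z$-connection on $\bP^1-S$ lifts to $G$, since its bundle is trivial. Twisting by a $Z$-local system, we can prescribe the lifts of its formal types at all points other than $z_1$. At $z_1$ all lifts are isomorphic, because $T\dot\varphi$ is stable under $Z$. So two locally isomorphic connections have locally isomorphic lifts. This recovers \cite[Corollary 2]{Yi}.

\subsection{Two examples}\label{ss:examples}
\subsubsection{Two components for $\Sp_4$}
Let $e_1,f_1,e_2,f_2$ be a basis of $\bC^4$. Consider an alternating form with $\langle e_i,f_i\rangle=1$, and put
\[
p=\langle e_1,e_2\rangle\langle f_1,f_2\rangle,\qquad r=\langle e_1,f_2\rangle\langle f_1,e_2\rangle .
\]
These numbers can take arbitrary values, and the Pfaffian of the form is $\delta=1-p+r$. Assume that $\delta\ne0$. Let $g_i$ act by $\mathrm{diag}(c_i,c_i^{-1})$ on the plane spanned by $e_i,f_i$, and trivially on its orthogonal complement, where $c_1=2$ and $c_2=3$. Then $\delta$ depends only on the conjugacy class of the pair $(g_1,g_2)$. With $a_i=c_i-1$ and $b_i=c_i^{-1}-1$, direct computation gives
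\begin{align*}
\det(1-g_1g_2)&=a_1b_1a_2b_2\,\delta^2,\\
\tr(g_1g_2)&=\tr\,g_1+\tr\,g_2-4+(a_1b_2+b_1a_2)p-(a_1a_2+b_1b_2)r .
\end{align*}
These two numbers determine the characteristic polynomial of $g_1g_2$. Since $(a_1-b_1)(a_2-b_2)\neq0$, the functions $\delta$ and $\tr(g_1g_2)$ are affine coordinates on the $(p,r)$-plane. So there are two non-conjugate pairs, with opposite nonzero values of $\delta$, for which $-g_1g_2$ is unipotent.

Both pairs are irreducible. An invariant line would give a relation $2^a3^b=-1$, and an invariant Lagrangian plane would give $2^{\pm1}3^{\pm1}=1$. The classes of $-g_1$ and $g_2$ have dimension $6$. By Lemma \ref{l:smooth}, $-g_1g_2$ is principal unipotent and $h^1=0$. We obtain two cohomologically rigid connections with the same formal types.

\subsubsection{Generic monodromy for $E_8$}
Let $G=E_8$. Let $C_1$ be the class of involutions with centralizer of type $D_8$, and let $C_2$ be the unipotent class $4A_1$. Both have dimension $128$. By \cite[Theorems 1.1 and 1.2]{GM}, there is a pair $(s,u)\in C_1\times C_2$ that generates a Zariski dense subgroup and has principal unipotent product. Take $X=C_2\times C_2$, and consider the map
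\[
C_1\times C_2\to X,\qquad(s,u)\mapsto(sus,u).
\]
The image of the above pair generates a subgroup of index at most $2$ in $\langle s,u\rangle$, and its product $(su)^2$ is principal unipotent. So for the principal unipotent class, $\cM(C)$ is a single point by Corollary \ref{c:rigid}.

If $(s,u)$ and $(s',u)$ have the same image, then $ss'$ commutes with $u$ and with $sus$. So the map is injective on the nonempty open set where $sus$ and $u$ act irreducibly on $\fg$, and it is birational. Since $\mu(sus,u)=(su)^2$, the cover $Y\to T/W$ factors through the squaring map of $T/W$, which has degree $2^8$. By \eqref{eq:bound} and Lemma \ref{l:lattices}(ii), its degree is exactly $2^8$. Hence $\cM(C)$ consists of $256$ points for general $C$, and the bound in Theorem \ref{t:regular}(i) is attained.

\end{document}
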